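\documentclass[11pt]{article}

\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=1.0in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cc}{{\cal C}}
\newcommand{\cd}{{\cal D}}
\newcommand{\ch}{{\cal H}}
\newcommand{\ct}{{\cal T}}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\POL}{\mathrm{POL}}
\newcommand{\opt}{{\mathrm{opt}}}
\newcommand{\KL}{{\mathrm{KL}}}
\newcommand{\proof}{{\par\noindent {\bf Proof}\space\space}}
\newcommand{\proofbox}{\hfill$\Box$\par\medskip}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\title{A Constant Factor Approximation for Robustly Learning\\ Polynomial Threshold Functions}
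\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $k$, we give a $\poly\left(d,\frac1\epsilon\right)$ time algorithm that learns degree $k$ polynomial threshold functions with error $O(\opt+\eta)+\epsilon$, under the Gaussian distribution on $\reals^d$ and under the uniform distribution on $\{\pm1\}^d$. Here $\opt$ is the error of the best such function, and $\eta$ is the fraction of the sample that an adversary may replace. This answers a question of Diakonikolas, Kane, Kontonis, Liu and Zarifis \cite{DKKLZ24}, who obtained error $O(\eta^{1-c})+\epsilon$, for any constant $c>0$, in the Gaussian case. As in Daniely's approximation scheme for halfspaces \cite{Daniely15}, we run low degree polynomial regression on a localized distribution. The new ingredient is a procedure that finds a well spread hypercontractive distribution inside an arbitrary set of non-negligible measure.
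\end{abstract}

\section{Introduction}

A {\em polynomial threshold function} (PTF) of degree $k$ is a classifier $x\mapsto\sign(p(x))$, where $p$ is a polynomial of degree at most $k$ in $d$ variables. We study the problem of learning PTFs from unreliable data. Let $\cd$ be a distribution on $\reals^d\times\{\pm1\}$, let $\Err_\cd(h)=\Pr_{(x,y)\sim\cd}(h(x)\ne y)$, and let $\opt$ be the infimum of $\Err_\cd$ over degree $k$ PTFs. The learner asks for $m$ examples. These are drawn independently from $\cd$, and then an adversary who sees them all replaces up to $\eta m$ of them. The case $\eta=0$ is agnostic learning \cite{KSS94}, and the case $\opt=0$ is learning with nasty noise \cite{BEK02}. The learner gets an accuracy parameter $0<\epsilon\le\frac12$, knows neither $\opt$ nor $\eta$, and may output any classifier. We call it {\em efficient} if, for fixed $k$, its running time is $\poly\left(d,\frac1\epsilon\right)$.

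Without noise, PTFs are learnable by linear programming. With noise, there is strong evidence that two concessions are needed already for $k=1$: the marginal distribution must be restricted, and the error must be allowed to exceed $\opt+\epsilon$ (see section \ref{sec:related}). The two standard marginals are the Gaussian distribution and the uniform distribution on the cube, and the natural goal is an error that is linear in the noise.

For halfspaces under the Gaussian distribution this goal was reached using {\em localization} \cite{ABL17,Daniely15,DKS18}. For degree $k$ and noise rate $\eta$, the first efficient algorithm had error $\tilde O(\eta^{1/(k+1)})$ \cite{DKS18}. Diakonikolas, Kane, Kontonis, Liu and Zarifis \cite{DKKLZ24} improved it to $O_{k,c}(\eta^{1-c})$ for every $c>0$, and asked whether $\tilde O_k(\eta)$ or $O_k(\eta)$ is possible. On the cube, a fully polynomial algorithm was found only recently, for $k=1$ and with error $\eta^{\Omega(1)}$ \cite{CKSV25}. We obtain linear error in every degree, for both distributions.

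\begin{theorem}[main]\label{thm:main}
For every $k\ge1$ there is an algorithm with running time $d^{O(k)}\left(\frac1\epsilon\right)^{O_k(1)}$ that satisfies the following. If the marginal of $\cd$ is the standard Gaussian on $\reals^d$, or is uniform on $\{\pm1\}^d$, then with probability at least $0.9$ it returns a classifier $h$ with
\[
\Err_\cd(h)\le 17\cdot 9^k\,(\opt+\eta)+\epsilon~.
\]
\end{theorem}
Error $\Omega(\opt+\eta)$ is unavoidable regardless of running time, so for each $k$ the guarantee is optimal up to the constant.

{\bf Smooth marginals:} The theorem holds for every unknown marginal whose density with respect to one of the two distributions above is at most $M$. The error bound is unchanged, and the running time grows by a factor of $M^{O_k(1)}$.

{\bf Testable learning:} For $\eta=0$ the algorithm is also a tester-learner in the sense of \cite{RV23}. It accepts all the marginals just mentioned, and for an arbitrary marginal it is unlikely to accept and return a classifier with error above $17\cdot9^k\opt+\epsilon$.

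{\bf Open questions:} Our classifier is a decision list of PTFs of degree $4k$, and we do not know how to get the same error with a proper learner. The exponent of $\frac1\epsilon$ is triply exponential in $k$, and is enormous even for $k=1$. It would be interesting to make it universal, and to replace the factor $17\cdot 9^k$ in front of $\opt$ by an arbitrary constant larger than $1$.

\subsection{Components, the Algorithm, and Outline of the Proof}
We describe the three components of the algorithm: polynomial regression, hypercontractivity and localization. We then give the algorithm and a detailed form of the result (theorem \ref{thm:detailed}), which is proved in sections \ref{sec:proof} and \ref{sec:local}.

\subsubsection{Preliminaries}
{\bf Marginals.} Throughout, $d\ge2$, and $\lambda$ is either the standard Gaussian on $\reals^d$ or the uniform distribution on $\{\pm1\}^d$. The marginal $\cd_x$ is {\em $M$-smooth} if $\cd_x(A)\le M\lambda(A)$ for all $A$. To treat both cases at once we use a discrete {\em reference distribution} $\mu$. Given a perfect square $\ell$, it is the law of $X(z)$, where $z\in\{\pm1\}^{d\ell}$ is uniform and
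\[
X(z)_i=\frac{1}{\sqrt\ell}\sum_{j=1}^{\ell}z_{(i-1)\ell+j}~,\qquad i=1,\ldots,d~.
\]
For the cube we take $\ell=1$, so that $\mu=\lambda$. For the Gaussian we take $\ell$ polynomially large.
\\
{\bf Notation.} We write $\POL_{r,d}$ for the $d$-variate polynomials of degree at most $r$. We set $n=(d+1)^{16k}$, which bounds the dimension of every space of polynomials that we use. We let $z_+=\max(z,0)$ and $\sign(0)=-1$. Relative entropy, entropy and mutual information are denoted by $\KL$, $\Ent$ and $I$, and use natural logarithms.\footnote{As is customary, we ignore the precision of real inputs. On rational examples all our computations are exact, and take time polynomial in the bit length.}

\subsubsection{One-sided polynomial $\ell_1$-regression}
Let $(x_1,y_1),\ldots,(x_m,y_m)$ be examples with weights $u_i\ge0$, and let $\nu$ be a finitely supported distribution on $\reals^d$. For a label $b\in\{\pm1\}$ consider the linear program
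\begin{equation}\label{eq:lp}
\val_b(u,\nu)=\min\Big\{\sum_{i:\,y_i=b}u_i\cdot g(x_i)_+\;:\;g\in\POL_{4k,d},\ \E_\nu g=1\Big\}~.
\end{equation}
It is a one-sided variant (compare \cite{KT14}) of the $\ell_1$-regression of \cite{KKMS08}. If its value is small, few examples with label $b$ satisfy $g(x)>\frac12$, so it is safe to predict $-b$ there. If its value is large then, by duality, a portion of the examples with label $b$ has exactly the same moments as $\nu$ up to degree $4k$.

\subsubsection{Hypercontractivity}
We use two classical inequalities on the cube.
\begin{theorem}[Bonami, see {\cite[Chapter 9]{OD14}}]\label{thm:bonami}
If $f:\{\pm1\}^N\to\reals$ has degree at most $r$ then $\E f^4\le 9^r(\E f^2)^2$.
\end{theorem}
\begin{theorem}[reverse hypercontractivity \cite{Borell82,MORSS06}]\label{thm:reverse}
Let $0\le\rho<1$, and let $w,w'$ be uniform points of a cube whose coordinate pairs are independent and satisfy $\E w_jw'_j=\rho$. For all $\{0,1\}$-valued $\phi,\phi'$ we have $\E\,\phi(w)\phi'(w')\ge(\E\phi\cdot\E\phi')^{\frac1{1-\rho}}$.
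\end{theorem}
We call a distribution $\nu$ on $\reals^d$ {\em hypercontractive} if
\[
\E_\nu g^4\le 2\cdot 9^r\,(\E_\nu g^2)^2\qquad\text{for all }r\le4k\text{ and }g\in\POL_{r,d}~.
\]
For such $\nu$, both outcomes of (\ref{eq:lp}) are useful. When the value is small, the set $\{g>\frac12\}$ has constant $\nu$-measure. When the value is large for both labels, the two matching portions cannot be separated by a degree $k$ PTF, so a constant fraction of them is noise.

\subsubsection{Localization}
The key idea of \cite{Daniely15} is that regression of constant degree gives a multiplicative guarantee, provided that it is run only on the region where the label is still uncertain. The analysis then reduces to tail bounds for the localized distribution. For halfspaces the region is a strip, and the bounds can be computed explicitly.

For PTFs the uncertain region $U$ is cut out by many polynomial inequalities, and the conditioned distribution can be badly behaved \cite{DKKLZ24}. For example, if $U$ consists of the half-cube $\{x_1=1\}$ and a $\delta$ fraction of the other half, then $g=1-x_1$ has $\E g^4/(\E g^2)^2\approx\frac1\delta$. We make no attempt to understand the shape of $U$. Instead, we show that {\em every} set of measure $\alpha$ supports a hypercontractive distribution that, as far as PTFs can tell, is spread over a set of measure $\alpha^{O_k(1)}$. Moreover, it can be found using only membership queries to the set (lemma \ref{lem:local}). The algorithm can answer these queries by itself, because it has constructed $U$.

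\subsubsection{The algorithm and its analysis}
The algorithm builds a decision list, and $U$ is the set of points not yet covered by a rule. Each round localizes to $U$, discards evidently noisy data, and adds one rule.

\begin{algorithm}[H]
\caption{Robust learning of degree $k$ PTFs}\label{alg:main}
\begin{algorithmic}
\STATE {\bf Input:} Examples $(x_1,y_1),\ldots,(x_m,y_m)$.
\STATE {\bf Parameters:} $\alpha,\gamma>0$ and $T,\ell\in\mathbb N$.
\end{algorithmic}
\begin{algorithmic}[1]
\STATE Set $U=\reals^d$ and $u_i=\frac1m$ for all $i$. Start with an empty list of rules.
\FOR{$T$ rounds}
\STATE\label{step:local} Find a hypercontractive $\nu$ on $U$ using lemma \ref{lem:local}. If this fails, skip to the next round.
\WHILE{$\val_{+1}(u,\nu)\ge\gamma$ and $\val_{-1}(u,\nu)\ge\gamma$}
\STATE\label{step:discard} Find the weights $v^{+1},v^{-1}$ of lemma \ref{lem:dual}, and replace $u$ by $u-v^{+1}-v^{-1}$.
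\ENDWHILE
\STATE\label{step:rule} Take $b$ with $\val_b(u,\nu)<\gamma$ and a minimizer $g$ of (\ref{eq:lp}). Append the rule ``if $g(x)>\frac12$, predict $-b$'', and replace $U$ by $U\cap\{g\le\frac12\}$.
\ENDFOR
\STATE Return $U$ and the classifier $h$ that follows the first applicable rule, and equals $1$ on $U$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[main -- detailed]\label{thm:detailed}
Let $k,M\ge1$ and $0<\epsilon\le\frac12$. There is a choice of $m,\alpha,\gamma,T,\ell$ for which algorithm \ref{alg:main} runs in time $d^{O(k)}\left(\frac M\epsilon\right)^{O_k(1)}$ and, for every distribution $\cd$ and every adversary, satisfies both of the following with probability at least $0.9$:
\begin{itemize}
\item $\Err_\cd(h)\le17\cdot9^k(\opt+\eta)+\cd_x(U)+\frac\epsilon2$.
\item $\lambda(U)\le\frac{\epsilon}{4M}$.
\end{itemize}
\end{theorem}
If $\cd_x$ is $M$-smooth then $\cd_x(U)\le\frac\epsilon4$, so theorem \ref{thm:main} and its extension to smooth marginals follow.

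{\bf Proof outline.} A constant fraction of the weight discarded in step \ref{step:discard} is noise, so the total discarded weight is $O_k(\opt+\eta)$. Each rule errs on at most $2\gamma$ of the remaining weight. While $\mu(U)\ge\alpha$, each round is likely to cover new measure $\alpha^{O_k(1)}$. Thus polynomially many rounds suffice, and a polynomially small $\gamma$ makes the errors of the rules negligible. Most of the work is in step \ref{step:local}, which section \ref{sec:local} handles in three steps:
\begin{enumerate}
\item In section \ref{sec:sections} we define random {\em sections}, which are affine images of a cube of constant dimension. Bonami's inequality holds on each of them, and a random section lies entirely in $U$ with probability at least $\alpha^{O_k(1)}$. Also, a random point of a section carries only a small fraction of the information about that section.
\item In section \ref{sec:split} we consider a mixture of sections. If the mean of each polynomial varies little from section to section, the mixture is hypercontractive. This is a spectral condition. When it fails, we find a way to split the sections into two classes so that a single point reveals a noticeable fraction of the information about the class.
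\item In section \ref{sec:procedure} we split repeatedly, following a random branch. The two information bounds imply that the splits have total expected entropy $O_k\left(\log\frac1\alpha\right)$. The process therefore ends at a hypercontractive mixture that still has probability $\alpha^{O_k(1)}$.
\end{enumerate}

\subsection{Related work}\label{sec:related}
{\bf Upper bounds.} Polynomial regression \cite{KKMS08} learns Gaussian PTFs agnostically with error $\opt+\epsilon$ in time $d^{\tilde O(k^2/\epsilon^2)}$ \cite{PSW26}. With $d^{\poly(k/\epsilon)}$ time, nasty noise can be handled with error $2\eta+\epsilon$ \cite{KSTV25}, or $\eta+\epsilon$ using randomized classifiers \cite{KSTiV26}. The tester-learner for PTFs in \cite{STW24} also has an exponent of $d$ that grows with $\frac1\epsilon$.

Among efficient algorithms, the closest to ours is that of \cite{DKKLZ24}. It too builds a decision list by localizing repeatedly, but it controls the localized distributions through a decomposition theory for Gaussian polynomials. On the cube, \cite{DK19} gave a dimension independent guarantee for every degree, with a tolerated noise rate that is an extremely small function of the desired error. For halfspaces on the cube, \cite{CKSV25} achieved error $O(\opt^{1/25})+\epsilon$.

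Recently, \cite{DKM26,DIKM26} obtained error $(1+c)\opt+\epsilon$ under log-concave and Gaussian-smooth marginals, in time polynomial in $d$ and quasi-polynomial in $\frac1\epsilon$. Like us, they split until low degree moments are well behaved. Their results concern classifiers that depend on a bounded number of directions, whereas a general PTF of degree $k\ge2$ depends on all $d$.
\\
{\bf Lower bounds.} For arbitrary marginals, a constant approximation ratio is hard even for halfspaces, under a standard average case assumption \cite{Daniely16}. Under the Gaussian distribution, error $\opt+\epsilon$ requires super-polynomial time in the statistical query model \cite{DKPZ21} and under lattice assumptions \cite{DKR23}.
\\
{\bf Techniques.} Besides \cite{Daniely15}, we borrow from several places. The duality between moment matching and polynomial bounds is used for testable learning in \cite{GKK23}. Random identification of variables is used for local decoding in \cite{BSS18}. Lemma \ref{lem:contain} follows the usual iterated Cauchy--Schwarz argument for finding cubes in dense sets \cite{Gowers01}, with reverse hypercontractivity in its place; see \cite{HHM18} for related hitting results. Lemma \ref{lem:trim} is a form of the outlier removal of \cite{DV04}. The potential argument in section \ref{sec:procedure} is in the spirit of correlation rounding \cite{BRS11,RT12}.

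\section{Proof of theorem \ref{thm:detailed}}\label{sec:proof}
Step \ref{step:local} is carried out by the following lemma, proved in section \ref{sec:local}.

\begin{lemma}[localization]\label{lem:local}
For every $k$ there are a positive integer $a=a(k)$ and a randomized procedure as follows. Given $0<\alpha\le\frac12$, $\ell$, and a membership oracle for $U\subset\reals^d$, it runs in time $\poly(d^k,\ell,\alpha^{-a})$, and either fails or lists a finitely supported hypercontractive distribution $\nu$ on $U$. If $\mu(U)\ge\alpha$, then with probability at least $\frac12$ it returns a $\nu$ such that for all $g\in\POL_{4k,d}$,
\begin{equation}\label{eq:spread}
\nu\left(g>\tfrac12\right)\ge9^{-8k}\quad\Longrightarrow\quad\mu\left(U\cap\left\{g>\tfrac12\right\}\right)\ge\alpha^a~.
\end{equation}
\end{lemma}
We need three more lemmas, all elementary.

\begin{lemma}[positivity]\label{lem:positive}
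If a random variable $Y$ satisfies $\E Y\ge0$, $\E Y^2>0$ and $\E Y^4\le C(\E Y^2)^2$, then $\Pr(Y>0)\ge\frac1{4C}$.
\end{lemma}
\proof
By H\"older's inequality, $(\E|Y|)^2\ge(\E Y^2)^3/\E Y^4\ge\E Y^2/C$. Since $\E Y\ge0$ we have $\E Y_+\ge\frac12\E|Y|$. Finally, $(\E Y_+)^2\le\E Y^2\cdot\Pr(Y>0)$ by Cauchy--Schwarz.
\proofbox

\begin{lemma}[duality]\label{lem:dual}
If $\val_b(u,\nu)\ge\gamma$ then there are weights $0\le v^b_i\le u_i$, which vanish when $y_i\ne b$, such that $\sum_iv^b_i\,g(x_i)=\gamma\,\E_\nu g$ for all $g\in\POL_{4k,d}$. They can be found by linear programming.
\end{lemma}
\proof
As $v$ ranges over the allowed weights, the functionals $g\mapsto\sum_iv_ig(x_i)$ form a compact convex set. If $\gamma\E_\nu$ is not in this set, then some $g\in\POL_{4k,d}$ separates them:
\[
\gamma\,\E_\nu g>\max_v\sum_iv_ig(x_i)=\sum_{i:\,y_i=b}u_i\cdot g(x_i)_+\ge0~.
\]
Dividing $g$ by $\E_\nu g$ shows that $\val_b(u,\nu)<\gamma$.
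\proofbox

\begin{lemma}[matching moments imply noise]\label{lem:noise}
Let $\nu$ be hypercontractive, and let $v^{+1},v^{-1}$ be as in lemma \ref{lem:dual}. The weights $v^{+1}+v^{-1}$ sum to $2\gamma$. For every $p\in\POL_{k,d}$, they put at least $\frac{\gamma}{8\cdot9^k}$ on examples that $\sign(p)$ misclassifies.
\end{lemma}
\proof
Each $v^b/\gamma$ is a probability distribution under which $p$, $p^2$ and $p^4$ have the same expectations as under $\nu$. If $\E_\nu p^2=0$, then $p$ vanishes on the support of $v^{+1}$, and all these examples are misclassified. Otherwise we use lemma \ref{lem:positive} with $C=2\cdot9^k$. If $\E_\nu p\ge0$, we apply it to $p$ under $v^{-1}/\gamma$. If $\E_\nu p<0$, we apply it to $-p$ under $v^{+1}/\gamma$.
\proofbox

\proof (of theorem \ref{thm:detailed})
With $a$ from lemma \ref{lem:local}, set
\[
\alpha=\frac1{\lceil8M/\epsilon\rceil}~,\qquad T=16\alpha^{-a}~,\qquad\gamma=\frac{\epsilon}{16T}~,\qquad\xi=\frac{\epsilon}{100\cdot9^k}~.
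\]
Take $\ell=1$ for the cube and $\ell=(18dkT/\alpha)^2$ for the Gaussian. Decision lists with at most $T$ rules of degree $4k$ have VC dimension $O(nT\log(nT))$, and so do the possible sets $U$. Fix a degree $k$ PTF $h^*$ with $\Err_\cd(h^*)\le\opt+\xi$. By uniform convergence \cite{Vapnik98}, we can choose $m=O(nT\log(nT)/\xi^2)$ so that the following holds with probability $0.99$. On the sample {\em before} corruption, the errors of $h^*$ and of all these lists, and the frequencies of all these sets, are within $\xi$ of their values under $\cd$. We assume that this event holds.

{\em The error.} The PTF $h^*$ misclassifies at most an $\opt+\eta+2\xi$ fraction of the input examples. Weights never become negative, so by lemma \ref{lem:noise} the total weight $W$ subtracted in step \ref{step:discard} satisfies
\begin{equation}\label{eq:discarded}
W\le16\cdot9^k(\opt+\eta+2\xi)~.
\end{equation}
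Consider a rule created in step \ref{step:rule}. An example that it misclassifies has $y_i=b$ and $g(x_i)>\frac12$. Since $\val_b(u,\nu)<\gamma$, these examples have total weight at most $2\gamma$ when the rule is created, and their weight can only decrease later. Hence the input examples outside $U$ that $h$ misclassifies form at most a $W+2\gamma T$ fraction of the input.

An original example on which $h$ errs was replaced by the adversary, or lies in $U$, or is one of the examples just counted. Therefore, by (\ref{eq:discarded}),
\begin{eqnarray*}
\Err_\cd(h)&\le&\eta+(\cd_x(U)+\xi)+(W+2\gamma T)+\xi\\
&\le&17\cdot9^k(\opt+\eta)+\cd_x(U)+\frac\epsilon8+(32\cdot9^k+2)\xi~,
\end{eqnarray*}
and the last two terms sum to less than $\frac\epsilon2$.

{\em The uncovered set.} Consider a round that starts with $\mu(U)\ge\alpha$. Whatever happened earlier, with probability at least $\frac12$ step \ref{step:local} returns a $\nu$ satisfying (\ref{eq:spread}). The polynomial of step \ref{step:rule} has $\E_\nu(g-\frac12)>0$. By lemma \ref{lem:positive},
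\[
\nu\left(g>\tfrac12\right)\ge\frac{1}{8\cdot9^{4k}}\ge9^{-8k}~,
\]
so $\mu(U)$ drops by at least $\alpha^a$. Such a drop can occur at most $\alpha^{-a}=\frac T{16}$ times. As $T\ge32$, a Chernoff bound shows that the final $U$ has $\mu(U)<\alpha$ with probability at least $0.99$. This proves the second item for the cube.

For the Gaussian, note that $U$ is defined by at most $T$ inequalities of degree $4k$. Thus every axis-parallel line splits into at most $8kT+1$ points and open intervals, on each of which the indicator of $U$ is constant. By the Berry--Esseen theorem, a coordinate of $\mu$ and a standard Gaussian give any point or interval the same probability up to $2/\sqrt\ell$. Replacing the coordinates one at a time gives
\[
|\lambda(U)-\mu(U)|\le\frac{2d(8kT+1)}{\sqrt\ell}\le\alpha~,
\]
and so $\lambda(U)\le2\alpha\le\frac{\epsilon}{4M}$.

{\em Running time.} Step \ref{step:discard} removes weight $2\gamma$, so it is executed at most $\frac1{2\gamma}$ times overall. The linear programs have $O(m+n)$ variables and constraints. In the program of lemma \ref{lem:dual} the weights $u$ appear only on the right hand side. So if we use basic solutions, their common denominator gains only polynomially many bits in each execution. A membership query to $U$ amounts to evaluating at most $T$ polynomials. The total time is $\poly(d^k,\alpha^{-a})=d^{O(k)}\left(\frac M\epsilon\right)^{O_k(1)}$.
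\proofbox

The same proof gives the tester-learner. Let $\eta=0$, and accept if at most an $\frac\epsilon3$ fraction of the examples lie in $U$. On the event above, acceptance implies $\cd_x(U)\le\frac\epsilon3+\xi\le\frac\epsilon2$, and hence $\Err_\cd(h)\le17\cdot9^k\opt+\epsilon$. If $\cd_x$ is $M$-smooth, the fraction is at most $\frac\epsilon4+\xi\le\frac\epsilon3$, and we accept.

\section{Hypercontractive distributions inside dense sets}\label{sec:local}
This section proves lemma \ref{lem:local}. We fix the following constants, which depend only on $k$:
\[
B=9^{8k}~,\qquad s=2B^{29}~,\qquad N=2^s-1~,\qquad a=21(N+1)^N~.
\]
We also set
\[
L=(N+1)^N\ln\frac1\alpha~,\qquad K=e^{20L}~,\qquad\Lambda=\left(2^Nn\ell\lceil L\rceil\right)^4~.
\]
Both $K$ and $\Lambda$ are $\poly(d^k,\ell,\alpha^{-a})$, and $\Lambda$ is much larger than $B^{15}$.

\subsection{Random sections}\label{sec:sections}
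Let $\Gamma=\{\pm1\}^s$ and $e=(1,\ldots,1)\in\Gamma$. Let $\ct$ be the set of functions $t:\Gamma\to\{\pm1\}$ with $t(e)=1$. It is a copy of $\{\pm1\}^N$, and a group under pointwise multiplication. A {\em section} is a pair $H=(\sigma,\pi)$, where $\sigma\in\{\pm1\}^{d\ell}$ and $\pi:\{1,\ldots,d\ell\}\to\Gamma$. Its {\em points} are
\[
x_H(t)=X(z)~,\quad\text{where }z_j=\sigma_j\cdot t(\pi(j))~,\qquad t\in\ct~.
\]
In words, the bits with $\pi(j)=e$ are frozen, and the others are divided into $N$ blocks that are flipped as units. We write $H\subset U$ if all $2^N$ points are in $U$.

Let $P$ be the uniform distribution on sections. For any distribution $Q$ on sections, let $\nu_Q$ be the law of $x_H(t)$, where $H\sim Q$ and $t\in\ct$ is uniform and independent of $H$. Note that $\nu_P=\mu$. For a polynomial $f$, we write
\[
\bar f(H)=\E_tf(x_H(t))~,\qquad\|f\|_H^2=\E_tf(x_H(t))^2~.
\]
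Since $x_H(t)$ is an affine function of $t$, theorem \ref{thm:bonami} gives
\begin{equation}\label{eq:bonami}
\E_tf(x_H(t))^4\le9^r\|f\|_H^4\qquad\text{for all }H\text{ and }f\in\POL_{r,d}~.
\end{equation}

\begin{lemma}\label{lem:contain}
For every $U$ we have $P(H\subset U)\ge\mu(U)^{(N+1)^N}$.
\end{lemma}
\proof
Identify $\Gamma\setminus\{e\}$ with $\{1,\ldots,N\}$. We can generate $\pi$ by first assigning each index $j$ to a uniform block in $\{1,\ldots,N\}$, and then independently freezing it with probability $\frac1{N+1}$. Fix the assignment to blocks. Let $w_i$ be the restriction of $\sigma$ to block $i$, and let $w'_i$ be obtained from $w_i$ by flipping its unfrozen bits. On block $i$, the string $z$ that defines $x_H(t)$ equals $w_i$ if $t(i)=1$, and equals $w'_i$ otherwise.

The pairs $(w_i,w'_i)$ are independent. Moreover, $w_i$ and $-w'_i$ are as in theorem \ref{thm:reverse}, with $\rho=1-\frac2{N+1}$. Applying that theorem with $\phi'(w)=\phi(-w)$, we get for every $\{0,1\}$-valued $\phi$ that
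\begin{equation}\label{eq:block}
\E\,\phi(w_i)\phi(w'_i)\ge(\E\phi)^{N+1}~.
\end{equation}
Let $p_i$ be the probability that $x_H(t)\in U$ for all $t$ with $t(i+1)=\cdots=t(N)=1$. Then $p_0=\mu(U)$, and we need to bound $p_N$. Condition on the pairs of all blocks other than $i$. The event defining $p_{i-1}$ then has the form $\phi(w_i)=1$, and the event defining $p_i$ is $\phi(w_i)\phi(w'_i)=1$, with the same $\phi$. By (\ref{eq:block}) and Jensen's inequality, $p_i\ge p_{i-1}^{N+1}$. The lemma follows by induction on $i$ and averaging over the assignment.
\proofbox

\begin{lemma}\label{lem:entropy}
For every distribution $Q$ on sections, $s\cdot\KL(\nu_Q\|\mu)\le\KL(Q\|P)$.
\end{lemma}
\proof
Let $\chi_1,\ldots,\chi_s\in\ct$ be the coordinate functions of $\Gamma$, and fix $t\in\ct$. The $j$'th bits of the strings that define $x_H(t\chi_1),\ldots,x_H(t\chi_s)$ form the vector $\sigma_j\,t(\pi(j))\cdot\pi(j)\in\{\pm1\}^s$. Under $P$, this is a uniform sign times an independent uniform vector, and different $j$'s are independent. So under $P$ these $s$ points have law $\mu^{\otimes s}$.

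Let $\nu_{Q,t}$ be the law of $x_H(t)$ for $H\sim Q$. Data processing, and superadditivity of relative entropy with respect to a product measure, give
\[
\sum_{i=1}^s\KL(\nu_{Q,t\chi_i}\|\mu)\le\KL(Q\|P)~.
\]
Now average over $t$. Each $t\chi_i$ is uniform in $\ct$, and $\KL(\nu_Q\|\mu)\le\E_t\KL(\nu_{Q,t}\|\mu)$ by convexity.
\proofbox

\subsection{Testing and splitting a mixture of sections}\label{sec:split}
A {\em pool} $\ch$ is a finite multiset of sections, which we identify with the uniform distribution on it. We call it {\em balanced} if
\begin{equation}\label{eq:balanced}
\Var_{H\sim\ch}\big(\bar f(H)\big)\le\frac1{2B}\Var_{\nu_\ch}(f)\qquad\text{for all }f\in\POL_{8k,d}~.
\end{equation}
This says that an explicit rational matrix of dimension at most $n$ is positive semidefinite. In polynomial time we can therefore verify (\ref{eq:balanced}) or find an $f$ that violates it.

\begin{lemma}\label{lem:balanced}
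If $\ch$ is balanced then $\nu_\ch$ is hypercontractive.
\end{lemma}
\proof
Write $\nu=\nu_\ch$, and let $g\in\POL_{r,d}$ with $r\le4k$. For $f=g^2$ we have $\bar f(H)=\|g\|_H^2$. By (\ref{eq:bonami}) and (\ref{eq:balanced}),
\[
\E_\nu g^4\le9^r\,\E_{H\sim\ch}\,\bar f(H)^2\le9^r\Big((\E_\nu g^2)^2+\frac1{2B}\E_\nu g^4\Big)~.
\]
Since $9^r\le B$, rearranging gives the claim.
\proofbox

Before testing a pool we {\em trim} it, so that a violation of (\ref{eq:balanced}) cannot be caused by extremely rare sections alone.

\begin{lemma}\label{lem:trim}
Given a pool of $\Lambda^{14}$ sections, one can delete at most a $\frac1\Lambda$ fraction of them, in time $\poly(\Lambda)$, so that the remaining pool $\ch$ satisfies $\|f\|_H^2\le\Lambda^2\,\E_{\nu_\ch}f^2$ for all $H\in\ch$ and $f\in\POL_{8k,d}$.
\end{lemma}
\proof
Let $\psi(x)$ be the vector of all monomials of degree at most $8k$ in $\sqrt\ell\,x$. At a point of a section, its entries are integers of absolute value at most $\ell^{8k}$. Let $J=2^N\Lambda^{14}$ be the initial number of points, counted with multiplicity. Let $G=\sum_x\psi(x)\psi(x)^\top$, where the sum is over the points of the current pool, and let $G^\dagger$ be its pseudo-inverse. As long as one of these points has $\psi(x)^\top G^\dagger\psi(x)>\Lambda^2/J$, delete its section. At the end, for every remaining point $x$ and every $f=\langle c,\psi\rangle$, Cauchy--Schwarz gives
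\[
f(x)^2\le\frac{\Lambda^2}{J}\,c^\top Gc\le\Lambda^2\,\E_{\nu_\ch}f^2~.
\]
It remains to count deletions. The product of the nonzero eigenvalues of $G$ is, up to sign, a coefficient of its characteristic polynomial. It is thus a positive integer, and it is at most $(Jn\ell^{16k})^n$. A deletion either lowers the rank of $G$, which happens at most $n$ times, or multiplies this product by at most $1-\Lambda^2/J$. So the number of deletions is at most
\[
n+(n+1)\cdot\frac{J}{\Lambda^2}\cdot n\ln(Jn\ell^{16k})\le\Lambda^{13}~.
\]
Here we used that $2^Nn^2\le\sqrt\Lambda$ and $\ln(Jn\ell^{16k})\le32k\ln\Lambda\le\frac14\sqrt\Lambda$.
\proofbox

Call an event about $H$ {\em simple} if it is a conjunction of at most two linear inequalities, strict or not, in the values of the monomials of degree at most $16k$ at the $2^N$ points of $H$. Simple events have VC dimension $O(2^Nn)$. A pool {\em represents} $Q$ if it gives every simple event the same probability as $Q$ does, up to $\Lambda^{-6}$. By uniform convergence, $\Lambda^{14}$ independent samples from $Q$ represent it with probability at least $1-e^{-\Lambda}$. If $\ch$ is obtained by trimming a pool that represents $Q$, then for every simple event $F$,
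\begin{equation}\label{eq:transfer}
|Q(F)-\ch(F)|\le\frac2\Lambda\qquad\text{and}\qquad Q(F)\ge\frac{\ch(F)}2-\Lambda^{-6}~.
\end{equation}
By averaging, the first bound extends to events about $(H,t)$ that are simple for each fixed $t$.

\begin{lemma}[splitting]\label{lem:split}
Given a trimmed pool $\ch$ that is not balanced, one can find in time $\poly(\Lambda)$ the indicator $Z$ of a simple event with the following property. Suppose that the pool represented $Q$ before trimming. Then for $H\sim Q$, $Z=Z(H)$ and $x=x_H(t)$ with $t$ uniform,
\[
s\cdot I(x;Z)\ge2\Ent(Z)\qquad\text{and}\qquad\Ent(Z)\ge\Lambda^{-6}~.
\]
\end{lemma}
\proof
Find $f$ that violates (\ref{eq:balanced}). Its variance is positive, because $\Var_\ch(\bar f)\le\Var_{\nu_\ch}(f)$. We normalize it so that\footnote{Only $f^2$ and the sign of $\bar f$ are used to define $Z$, so no square root has to be computed.}
\[
\E_{\nu_\ch}f=0~,\qquad\E_{\nu_\ch}f^2=1~,\qquad\E_\ch\bar f^2>\frac1{2B}~.
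\]
By lemma \ref{lem:trim}, $\|f\|_H\le\Lambda$ for all $H\in\ch$. Let $\tau_0=(18B)^2$. We distinguish two cases.

{\em Case 1: some integer $\tau\ge\tau_0$ has $\ch(\|f\|_H\ge\tau)\ge\tau^{-5}$.} Then $\tau\le\Lambda$. Let $Z$ indicate that $\|f\|_H^2\ge\tau^2$, let $q=Q(Z=1)$, and let $A=\{x:f(x)^2\ge\tau^2/4\}$. By (\ref{eq:transfer}) and Markov's inequality,
\[
q\ge\frac1{2\tau^5}-\frac1{\Lambda^6}\ge\frac1{4\tau^5}~,\qquad\nu_Q(A)\le\frac4{\tau^2}+\frac2\Lambda\le\frac3\tau~.
\]
On the other hand, by (\ref{eq:bonami}) and the Paley--Zygmund inequality, every section with $Z=1$ has at least a $\frac9{16B}\ge\frac1{2B}$ fraction of its points in $A$. The relative entropy between Bernoulli distributions with means $\beta$ and $\beta'$ is at least $\beta\ln(\beta/\beta')-\beta\ge\beta\ln\frac{\beta}{3\beta'}$. So, by data processing,
\[
I(x;Z)\ge q\cdot\KL\big(\nu_{Q|Z=1}\,\|\,\nu_Q\big)\ge\frac{q}{2B}\ln\frac{\tau}{18B}\ge\frac{q\ln\tau}{4B}~.
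\]
Also, $\Ent(Z)\le q\left(1+\ln\frac1q\right)\le6q\ln\tau$. Hence $I(x;Z)\ge\frac{\Ent(Z)}{24B}\ge\frac2s\Ent(Z)$. Moreover, $\Ent(Z)\ge I(x;Z)\ge\frac1{16B\Lambda^5}\ge\Lambda^{-6}$.

{\em Case 2: there is no such $\tau$.} Let $Z$ indicate that $\bar f(H)>0$. We first compute with $H\sim\ch$. Since $|\bar f(H)|\le\|f\|_H$,
\[
\E\bar f^4\le\tau_0^4+\sum_{\tau\ge\tau_0}\frac{(\tau+1)^4-\tau^4}{\tau^5}\le2\tau_0^4~.
\]
Using $\E\bar f=0$, H\"older's inequality, and $B\ge8\cdot18^4$, we obtain
\[
\Cov(Z,f(x))=\frac12\E|\bar f|\ge\frac{(\E\bar f^2)^{3/2}}{2(\E\bar f^4)^{1/2}}\ge\frac{1}{8\cdot18^4B^{11/2}}\ge c~,\qquad\text{where }c=B^{-7}~.
\]
Now $\Cov(Z,f(x))=\int_{-\infty}^\infty\Cov(Z,1_{f(x)>\theta})\,d\theta$. By Chebyshev's inequality the integrand is at most $\theta^{-2}$ in absolute value, so the range $|\theta|>\frac4c$ contributes at most $\frac c2$. Thus some $\theta$ has $\Cov(Z,1_{f(x)>\theta})\ge\frac{c^2}{16}$.

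By (\ref{eq:transfer}), passing from $\ch$ to $Q$ changes this covariance by at most $\frac6\Lambda\le\frac{c^2}{32}$. So under $Q$, the law of $(x,Z)$ is at total variation distance at least $\frac{c^2}{32}$ from the product of its marginals. Pinsker's inequality gives $I(x;Z)\ge\frac{c^4}{512}\ge B^{-29}=\frac2s$. Both claims follow, since $I(x;Z)\le\Ent(Z)\le1$.
\proofbox

\subsection{The localization procedure: proof of lemma \ref{lem:local}}\label{sec:procedure}
The procedure maintains a set $\cc$ of sections, initially $\{H:H\subset U\}$. It repeats the following at most $R=10\lceil L\rceil\Lambda^6$ times, and fails if it has not returned by then.
\begin{enumerate}
\item Draw sections from $P$ until $\Lambda^{14}+1$ of them lie in $\cc$. Fail if $\lceil 2K\rceil(\Lambda^{14}+1)$ draws do not suffice. Let $H'$ be the last of these sections, and let the others form a pool.
\item Trim the pool, obtaining $\ch$. If $\ch$ is balanced, return $\nu_\ch$.
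\item Otherwise, find $Z$ as in lemma \ref{lem:split}, and replace $\cc$ by $\{H\in\cc:Z(H)=Z(H')\}$.
\end{enumerate}
Testing whether $H\in\cc$ takes $2^N$ oracle calls and at most $R$ evaluations of simple events, so the running time is $\poly(K,\Lambda)$. A returned distribution is supported on $U$, and is hypercontractive by lemma \ref{lem:balanced}. It remains to assume that $\mu(U)\ge\alpha$ and prove (\ref{eq:spread}).

We analyze an idealized process, which differs from the procedure in two ways. It has no limit on the number of draws, and it halts as soon as a pool does not represent the distribution from which it was drawn. Let $\cc_0\supset\cc_1\supset\cdots\supset\cc_{i^*}$ be the sets that it visits, where $i^*\le R$ is the number of splits. Let $Q_i$ be $P$ conditioned on $\cc_i$, and define
\[
\Phi_i=s\cdot\KL(\nu_{Q_i}\|\mu)-\ln\frac1{P(\cc_i)}~.
\]
Since $\KL(Q_i\|P)=\ln\frac1{P(\cc_i)}$, lemma \ref{lem:entropy} says that $\Phi_i\le0$. By lemma \ref{lem:contain}, $\ln\frac1{P(\cc_0)}\le L$, and hence $\Phi_0\ge-L$.

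Suppose that $\cc_i$ is split using $Z_i$. Condition on the history up to and including the pool of that iteration. The section $H'$ still has law $Q_i$, so each side of the split is chosen with its probability under $Q_i$. Therefore, with entropy and information computed under $Q_i$,
\begin{eqnarray}
\E\ln\frac1{P(\cc_{i+1})}&=&\ln\frac1{P(\cc_i)}+\Ent(Z_i)~,\label{eq:mass}\\
\E\,\KL(\nu_{Q_{i+1}}\|\mu)&=&\KL(\nu_{Q_i}\|\mu)+I(x;Z_i)~.\nonumber
\end{eqnarray}
By lemma \ref{lem:split}, the expected increase of $\Phi$ is $s\cdot I(x;Z_i)-\Ent(Z_i)\ge\Ent(Z_i)$. Summing over the boundedly many iterations, we get
\[
\E\sum_{i<i^*}\Ent(Z_i)\le\E\,\Phi_{i^*}-\Phi_0\le L~.
\]
Each term of the sum is at least $\Lambda^{-6}$, so $\E\,i^*\le L\Lambda^6$. By (\ref{eq:mass}), we also have $\E\ln\frac1{P(\cc_{i^*})}\le2L$. By Markov's inequality, with probability at least $0.8$,
\begin{equation}\label{eq:good}
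i^*<R\qquad\text{and}\qquad P(\cc_{i^*})\ge\frac1K~.
\end{equation}
In any one iteration, the pool fails to represent $Q_i$ with probability at most $e^{-\Lambda}$. If $P(\cc_i)\ge\frac1K$, a Chernoff bound shows that the limit on the number of draws is exceeded with probability at most $e^{-\Lambda}$. We have $2Re^{-\Lambda}\le0.1$, and the sets $\cc_i$ are nested. So with probability at least $0.7$, (\ref{eq:good}) holds and neither of these failures occurs. In that case the actual procedure agrees with the idealized one. It returns $\nu=\nu_\ch$, where $\ch$ is trimmed from a pool that represents $Q=Q_{i^*}$.

By (\ref{eq:good}) we have $Q\le K\cdot P$, and so $\nu_Q\le K\mu$. Also, $\nu_Q$ is supported on $U$. If $g\in\POL_{4k,d}$ satisfies $\nu(g>\frac12)\ge\frac1B$, then (\ref{eq:transfer}) gives $\nu_Q(g>\frac12)\ge\frac1B-\frac2\Lambda\ge\frac1{2B}$. Since $\alpha\le\frac12$, we conclude that
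\[
\mu\left(U\cap\left\{g>\tfrac12\right\}\right)\ge\frac1{2BK}=\frac{\alpha^{20(N+1)^N}}{2B}\ge\alpha^a~,
\]
which is (\ref{eq:spread}).
\proofbox

\end{document}
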